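# Universality of the band-matrix crossover and a microscopic derivation of the DMPK equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-dimensional random band matrices, real or complex, with general independent entries, of size $N=O(W^2)$. At a real energy, the Green function converges to the endpoint of a Brownian motion on a Siegel half-space. As a consequence, the local spectrum converges to a point process that depends only on the symmetry class and on $N/((4-E^2)W^2)$, and that interpolates between the sine and Poisson processes. We also derive the DMPK equation at fixed disorder strength, and prove Gaussian conductance fluctuations with variance $2/(15\beta)$.

## 1. Introduction

### Previous results

Wang and Wolfs [WW] analyse the $\beta=2$ solution of the Dorokhov–Mello–Pereyra–Kumar (DMPK) equation and prove that the conductance variance tends to $1/15$. The equation itself is phenomenological. The underlying conjecture is that a disordered Hamiltonian obeys this one-parameter scaling whatever the law of its disorder. For band matrices, Fyodorov and Mirlin [FM] predicted that the parameter is $N/W^2$. The best known results are as follows.

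* For $W^2\ge N^{1+c}$, sine statistics were proved by Yau–Yin [YY] and, for general entries and profiles, by Erdős–Riabov [ER]. For a complex Gaussian model, the two-point function is known under a polylogarithmic separation [SS].
* For $W^2\log N\ll N$, Fan–Zou [FZ] proved Poisson statistics for a real Gaussian block model, using Drogin's localization theorem [Dr].
* For $N\asymp W^2$, Shcherbina [Sh] computed the second correlation function of characteristic polynomials. Ghosal–Remy [GR] recently obtained the limiting process, with eigenvector profiles and with its sine and Poisson endpoints, for the complex Gaussian block ring. Their limit is built from the unitary DMPK diffusion, and they use exact unitary invariance throughout.
* For Anderson-type strips, DMPK-type equations were derived with the disorder sent to zero first [BBD]. The variance $2/(15\beta)$ is Conjecture 2 there.

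To my knowledge the limiting spectrum at $N\asymp W^2$ was unknown for every real symmetric model and every non-Gaussian model. We treat both.

### The model

Let $\beta\in\{1,2\}$, with $\mathbb F=\mathbb R$ or $\mathbb C$ accordingly, and put $\theta=2/\beta-1$. As in [Sh], let
$$S=(1-W^2\Delta)^{-1},$$
where $\Delta$ is the Neumann Laplacian on $\{1,\dots,N\}$. Let $H=H^*$ have entries $\sqrt{S_{xy}}\,\xi_{xy}$. The $\xi_{xy}\in\mathbb F$, $x\le y$, are independent and satisfy
$$\mathbb E\xi_{xy}=0,\qquad \mathbb E|\xi_{xy}|^2=1,\qquad \mathbb E|\xi_{xy}|^p\le C_p\ \text{ for all }p.$$
If $\beta=2$ we also assume $\mathbb E\xi_{xy}^2=0$ for $x<y$. Discrete laws, such as random signs, are allowed.

Fix $E\in(-2,2)$. Put $m=(-E+i\sqrt{4-E^2})/2$ and $\rho=\operatorname{Im}m/\pi$. Throughout,
$$W\to\infty,\qquad N\ge W,\qquad \frac{N}{(4-E^2)W^2}\to t\in[0,\infty).$$

### The limit

Let $\mathfrak S_n$ be the set of matrices $X+iY$, with $X,Y$ self-adjoint $n\times n$ over $\mathbb F$ and $Y>0$. For $\beta=2$, let $B$ have independent complex Brownian entries with $\mathbb E|B_{ab}(s)|^2=s$. For $\beta=1$, replace $B$ by $(B+B^T)/\sqrt2$. Given $s_1,\dots,s_n\ge0$, solve
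$$dZ=2\,\hat Y^{1/2}\,dB\,\hat Y^{1/2},\qquad Z(0)=iI. \tag{1.1}$$
Here $\hat Y(s)$ is $Y=\operatorname{Im}Z$ with row and column $a$ set to zero while $s<s_a$.

Between the times $s_a$ this is Brownian motion for the invariant metric of a Siegel half-space. Hence it is well posed and stays in $\mathfrak S_n$. It has a self-adjoint limit $Z(\infty)$ by Lemma 1.

**Theorem 1 (Green function).** Let $x_1,\dots,x_n$ be distinct sites with $x_a/((4-E^2)W^2)\to s_a$. Then $H-E$ is invertible with probability tending to one, and
$$\left(\frac{(H-E)^{-1}_{x_ax_b}-\delta_{ab}\operatorname{Re}m}{\operatorname{Im}m}\right)_{a,b\le n}\Longrightarrow Z(\infty).$$

**Theorem 2 (universal crossover).** The eigenvalues $\lambda_k$ of $H$ satisfy
$$\sum_k\delta_{N\rho(\lambda_k-E)}\Longrightarrow\Xi_{\beta,t}$$
in the vague topology. The process $\Xi_{\beta,t}$ is the $n\to\infty$ limit of the spectrum of $(n/\pi)Z(\infty)^{-1}$, with $s_a$ independent and uniform on $[0,t]$. Its law is continuous in $t$. Moreover $\Xi_{\beta,0}=\mathrm{Sine}_\beta$, and $\Xi_{\beta,t}$ tends to the Poisson process as $t\to\infty$, both with unit intensity.

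In particular, fixed-energy sine statistics hold whenever $N/W^2\to0$, at any rate.

For transport, cut the wire at a site $L\le N-W^{1.1}$ and replace the part beyond $L$ by its mean self-energy. Attach clean half-line leads with unit hopping, and hence self-energy $m$, to the sites $1,\dots,n$. Let $H_L$ be the upper $L\times L$ corner of $H$, and let $P_n$ project onto the first $n$ sites. The reflection matrix is
$$r_W=1+2i\operatorname{Im}m\,\Big[\Big(H_L-E-mP_n-m\operatorname{diag}\big(\textstyle\sum_{y>L}S_{xy}\big)\Big)^{-1}\Big]_{n\times n}.$$

**Theorem 3 (DMPK equation).** Fix $n$ and let $L/((4-E^2)W^2)\to s>0$. The eigenvalues of $1-r_Wr_W^*$ converge in law to the position at time $s$ of the DMPK diffusion. This diffusion starts at $T_k=1$ and has generator
$$\sum_k\Big[\tfrac2\beta T_k^2(1-T_k)\partial_k^2+\Big(-\tfrac2\beta T_k^2+2T_k(1-T_k)\sum_{l\ne k}\frac{T_l}{T_k-T_l}\Big)\partial_k\Big]. \tag{1.2}$$

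For $\beta=2$ this is the ensemble of [WW] with $M=ns$.

**Theorem 4 (conductance fluctuations).** If $s\to0$ and $ns\to\infty$, then, in law and with all moments,
$$\sum_kT_k(s)-\frac n{1+ns}\Longrightarrow\mathcal N\Big(\frac{\beta-2}{3\beta},\ \frac2{15\beta}\Big).$$

**Scope.** Universality is proved in the law of the entries, for the profile $S$ above. The Poisson limit and the limit in Theorem 4 are taken after $W\to\infty$.

**Method.** We reveal $H$ row by row and replace the unrevealed part by an absorbing lead. This is a spatial version of the method of random characteristics [vSW]. The Green function is then nearly a martingale, and the Ward identity gives its bracket (§§3–4). A symmetry argument removes the lead (§5). Sampling entries of the Green function recovers the spectrum (§6).

## 2. The limiting diffusion

The process $Z$ is a conformal local martingale, meaning that $\langle Z_{ab},Z_{cd}\rangle=0$. Its other brackets are
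$$d\langle Z_{ab},\overline{Z_{cd}}\rangle=4(\hat Y_{ac}\hat Y_{db}+\theta\hat Y_{ad}\hat Y_{cb})\,ds. \tag{2.1}$$
So every principal submatrix is a process of the same kind, in the same filtration.

Let $U$ be a COE ($\beta=1$) or CUE ($\beta=2$) matrix, and let $C=i(1+U)(1-U)^{-1}$. Write $\mathcal P_{X+iY}$ for the law of $X+Y^{1/2}CY^{1/2}$. This is Hua's Poisson kernel.

**Lemma 1.** The limit $Z(\infty)$ exists. Given the past at a time $s\ge\max s_a$, its law is $\mathcal P_{Z(s)}$. If all $s_a=0$ and $r=(Z-i)(Z+i)^{-1}$, then the eigenvalues of $T=1-rr^*$ have generator (1.2).

*Proof.* By affine covariance we may assume $s=s_a=0$. Put $T'=1-r^*r$. By Itô's formula, $r$ is a bounded conformal martingale with
$$d\langle r_{ab},\overline{r_{cd}}\rangle=(T_{ac}T'_{db}+\theta T_{ad}T'_{cb})\,ds.$$
Hence it converges and $\mathbb E\int(\operatorname{tr}T)^2ds<\infty$, so the limit is unitary. Its law is invariant under $r\mapsto krk'$ for unitary $k,k'$, with $k'=k^T$ if $\beta=1$. So it is COE or CUE.

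At $r=\operatorname{diag}\sqrt{1-T_a}$, the increment has the covariance of $\sqrt{T_aT_b}\,dB_{ab}$. Second-order perturbation theory for $rr^*$ then gives (1.2). ∎

## 3. Revealing the matrix row by row

### Set-up

The rows of $S$ sum to one. Define $\mu$ by $2\sinh(\mu/2)=1/W$. For $x\le y$,
$$S_{xy}=\mathsf a_x\mathsf b_y\asymp\frac{e^{-\mu|x-y|}}W,\qquad \mathsf a_x=\frac{\cosh((x-\frac12)\mu)}{W^2\sinh\mu\,\sinh N\mu},\qquad \mathsf b_y=\cosh((N+\tfrac12-y)\mu).$$
Let $K_0\le K\le W^\varepsilon$, where $K_0$ is a large constant and $\varepsilon\le1/100$ is a small one. Implicit constants may depend on a moment order $p\ge2$, but not on $K$ or $W$. For $0\le j\le N$ and $\operatorname{Im}w>0$ define
$$D_j=\mathsf b_{j+1}\operatorname{diag}(\mathsf a_x)_{x\le j},\qquad \kappa_j=\frac{K\mathsf b_N+\sum_{y=j+1}^N\mathsf b_y}{\mathsf b_{j+1}},\qquad \Gamma_j=\kappa_jD_j,$$
$$G_j(w)=(H_j-E-w\Gamma_j)^{-1}.$$
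Then $\kappa_j\asymp\min(N-j+K,W)$ and $(\Gamma_j)_{zz}\lesssim e^{-\mu(j-z)}$. Put $N_0=\max(0,N-\lceil W^{1.1}\rceil)$, and call $j<N_0$ the *bulk*. In the bulk, $\kappa_j/W\to1$ uniformly.

We often drop the index $j$, and the argument $w$ when $w=m$. With $\nu=\mathsf b_{j+2}/\mathsf b_{j+1}\in[1-C/W,1]$,
$$\nu\kappa_{j+1}=\kappa-1,\qquad D_{j+1}=\nu(D\oplus S_{j+1,j+1}),\qquad \Gamma_{j+1}=(1-\kappa^{-1})\Gamma\oplus\gamma.$$
Here
$$\gamma=(\kappa-1)S_{j+1,j+1}=1-\operatorname{tr}D+\omega,\qquad \omega=KS_{j+1,N}-S_{j+1,j+1}.$$

The Ward identity is
$$G\Gamma G^*=G^*\Gamma G=Y:=\operatorname{Im}G/\operatorname{Im}m. \tag{3.1}$$
The matrix $R(w)=\Gamma^{1/2}G(w)\Gamma^{1/2}$ is the resolvent at $w$ of a self-adjoint matrix. For vectors $v,v'$ put $\mathcal Y=(v^*Yv)^{1/2}(v'^*Yv')^{1/2}$. For $|w-m|\le\operatorname{Im}m/2$ and $k\ge1$, the spectral theorem gives
$$\|R(w)\|\lesssim1,\qquad \|\Gamma^{1/2}G(w)v\|^2\lesssim v^*Yv,\qquad |v^*\partial_w^kG(w)v'|\lesssim\mathcal Y. \tag{3.2}$$

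Let $h=D^{1/2}\xi$ be column $j+1$ of $H$ above the diagonal. Put $\tilde G(w)=G((1-\kappa^{-1})w)$ and $Q=\tilde Ghh^*\tilde G$. Schur's formula reads
$$G_{j+1}(w)=\begin{pmatrix}\tilde G+gQ&-g\tilde Gh\\-gh^*\tilde G&g\end{pmatrix},\qquad g=\frac{-1}{E+\psi(w)+\eta(w)}, \tag{3.3}$$
where
$$\psi(w)=w+\operatorname{tr}D(G(w)-w),\qquad \eta(w)=h^*\tilde Gh-\operatorname{tr}DG(w)+\omega w-H_{j+1,j+1}.$$
Set
$$e=\psi(m)-m,\qquad q=1-m^2\psi'(m),\qquad \delta=e+\eta(m),\qquad \alpha=1+\kappa|e|+\kappa|\omega|.$$
Since $E+m=-1/m$, we have $g(m)=m/(1-m\delta)$.

If $|\delta|>1/2$, we replace $g$ by $0$ in (3.3). Let $\tau$ be the first $j$ at which one of the following fails, and freeze all processes at $\tau$:

* (a) no replacement has been made;
* (b) $|e_j|\le\kappa_j^{-1/2}$;
* (c) $\operatorname{Re}q_j\ge c_0$;
* (d) $\sum_{i\le j,\ i<N}\alpha_i\kappa_i^{-2}\le C_0$.

The constants $c_0$ and $C_0$ are chosen below.

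### Tools

Write $\mathbb E_j$ for expectation given $H_j$. Write $O_*(X)$ for a variable whose conditional $L^p$ norms are all $\lesssim X$. We use the standard facts
$$\xi^*v=O_*(\|v\|),\qquad \xi^*A\xi-\operatorname{tr}A=O_*(\|A\|_{HS}),$$
$$\operatorname{Cov}(\xi^*A\xi,\xi^*A'\xi)=\operatorname{tr}AA'+\theta\operatorname{tr}A^TA'+\sum_zk_zA_{zz}A'_{zz}. \tag{3.4}$$
The covariance is bilinear, and the $k_z$ are bounded fourth cumulants.

We also use the inequality $\|X\|_p^2\le\|\mathbb E_jX\|_p^2+(p-1)\|X-\mathbb E_jX\|_p^2$ of [RX]. Suppose that
$$\|\mathbb E_jX_{j+1}\|_p\le(1-c/\kappa_j)\|X_j\|_p+A_j/\kappa_j,\qquad \|X_{j+1}-\mathbb E_jX_{j+1}\|_p\le A_j\kappa_j^{-1/2}.$$
Then it gives
$$\|X_{j+1}\|_p^2\le(1-c/\kappa_j)\|X_j\|_p^2+C_pA_j^2/\kappa_j. \tag{3.5}$$
We apply this to variables set to zero after $\tau$. All one-step estimates are on the event $\{j<\tau\}$.

### Stability

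**Lemma 2.** For every $p$, $\mathbb P(\tau\le N)\lesssim K^{-p}$. Also $\|\alpha_j1_{j\le\tau}\|_p$ is $O(1)$ in the bulk and $O(\kappa_j^{1/4})$ everywhere.

*Proof.* By (b), $\|R(w)\|_{HS}^2\lesssim\kappa$. Hence $\eta=O_*(\kappa^{-1/2})$ and $|\mathbb E_j\eta|\lesssim\kappa^{-1}+|\omega|$. The same bounds hold for $g-g_0$, where $g_0=-1/(E+\psi)$, and for the first two derivatives of both at $m$. In particular, (a) fails at a given step with probability $O(\kappa^{-p})$.

Take the trace of (3.3) against $D_{j+1}$. Writing $\phi=\psi'-1+\operatorname{tr}D$, we have
$$\operatorname{tr}D\tilde G=\operatorname{tr}DG-w\phi/\kappa+O(\kappa^{-2}).$$
The form $h^*\tilde GD\tilde Gh$ has mean $\phi/\kappa+O(\kappa^{-2})$ and fluctuation $O_*(\kappa^{-3/2})$. Therefore
$$\psi_{j+1}(w)-w=\nu\Big[\psi-w+\frac{(g_0-w)\psi'}\kappa+\zeta(w)\Big].$$
Here $\zeta(m)$ and $\zeta'(m)$ are $O_*(\kappa^{-3/2})$ and have means $O((1+\kappa|\omega|)\kappa^{-2})$. Put $u=\kappa e$. Evaluating and differentiating at $m$ gives
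$$u_{j+1}=\Big(1-\frac{q+O(\kappa^{-1/2})}\kappa\Big)u+(\kappa-1)\zeta(m), \tag{3.6}$$
$$q_{j+1}=\nu q+(1-\nu)(1-m^2)+\nu\frac{q(1-q)}\kappa-\nu m^2\zeta'(m)+O(\kappa^{-3/2}). \tag{3.7}$$

*Condition (b).* By (c), we may apply (3.5) to (3.6). We have $A_j\lesssim1$ in the bulk and $A_j\lesssim1+K\kappa_j/W$ everywhere. Thus $\|u_j\|_p\lesssim1$ in the bulk, and in general
$$\|u_j\|_p^2\lesssim1+K^2(\kappa_j/W)^{c_1},$$
with $c_1\in(0,1]$ independent of $p$. Choosing $\varepsilon\le c_1/4$ gives the bounds on $\alpha_j$. Markov's inequality and a sum over $j$ handle (a) and (b).

*Condition (c).* At $w=m$,
$$|\phi|\le\|R\|_{HS}^2/\kappa=\operatorname{tr}D+\operatorname{Im}e/\operatorname{Im}m.$$
It follows that
$$\operatorname{Re}q\ge2(1-\operatorname{tr}D)(\operatorname{Im}m)^2-|e|/\operatorname{Im}m.$$
For $j\le N-W/2$ we have $1-\operatorname{tr}D\gtrsim1$. So there (a) and (b) imply $\operatorname{Re}q\ge4c_0$, for a small $c_0\le(\operatorname{Im}m)^2/8$.

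For later $j$, the drift of $\operatorname{Re}q$ in (3.7) is $O(1/\kappa)$. It is nonnegative when $c_0\le\operatorname{Re}q\le4c_0$, provided $K_0$ is large. So (c) can be the first to fail only if the martingale part of $q$ oscillates by $c_0$ during these last steps. The maximum of that martingale has $L^p$ norm $\lesssim(\sum\kappa_j^{-3})^{1/2}\lesssim1/K$.

*Condition (d).* In the bulk, (3.6) gives
$$|u_{j+1}|^2\le(1-c/W)|u_j|^2+C/W+\Delta M_j,$$
where $\Delta M_j$ are martingale differences of $L^p$ norm $O(W^{-1/2})$. Summing, $\sum_{\rm bulk}|u_j|^2\le CW^2$ outside an event of probability $O(W^{-p/2})$. The remaining part of the sum in (d) has norm $\lesssim\sum_{j\ge N_0}\kappa_j^{-7/4}\lesssim K^{-3/4}$. Take $C_0$ large. Since $p$ is arbitrary, the lemma follows. ∎

### Matrix entries

On the old sites put $\Delta G=\tilde G-G+gQ$. Expand $g=m+m^2\delta+m^3\delta^2+O(|\delta|^3)$ and use $\mathbb E_jQ=\tilde GD\tilde G$. Tested between any $H_j$-measurable vectors $v,v'$,
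$$\Delta G=m(Q-\mathbb E_jQ)+O_*(\mathcal Y\kappa^{-3/2}),\qquad Q=O_*(\mathcal Y/\kappa), \tag{3.8}$$
$$\mathbb E_j\Delta G=-m^2\tilde GD\tilde GD\tilde G+m^2\mathbb E_j[\delta Q]+m^3\mathbb E_j[\delta^2Q]+O(\mathcal Y\kappa^{-5/2}). \tag{3.9}$$
By (3.4) and $|\mathbb E_j\delta|\lesssim\alpha/\kappa$,
$$|\mathbb E_j\Delta G|\lesssim\alpha\mathcal Y/\kappa^2. \tag{3.10}$$
Extend $G_j$ by $mI$ on the sites beyond $j$.

**Lemma 3.** The stopped entries satisfy
$$\|(G_j)_{xy}\|_p\lesssim1,\qquad \|(G_N-G_{N_0})_{xy}\|_p\lesssim K^{-1/2}. \tag{3.11}$$
For $x\vee y\le j\le N_0$,
$$\|(G_j)_{xy}-m\delta_{xy}\|_p\lesssim W^{-1/2}\big(1+(j-x\vee y)/W\big)^{1/2}. \tag{3.12}$$

*Proof.* Since $Y_{xx}\lesssim|G_{xx}|$, (3.8) and (3.10) show that one step multiplies the conditional mean of $(1+|G_{xx}|^2)^p$ by at most $1+C\alpha/\kappa^2$. By (d), all moments of $Y_{xx}$ are bounded.

By (3.3), the entry $(x,y)$ jumps by $O(\kappa_{x\vee y}^{-1/2})$ in $L^p$ when it is created. Over any later range of steps, Burkholder's inequality bounds its change by
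$$C\Big(\sum\kappa_j^{-2}\Big)^{1/2}+C\sum\|\alpha_j1_{j<\tau}\|_{2p}\,\kappa_j^{-2}. \tag{3.13}$$
Lemma 2 gives the three claims. ∎

## 4. The diffusion limit

We now show that products of $G$ with $G$, as opposed to $G^*$, are small. Fix $x,y$, let $x\vee y\le j<N_0$, and put
$$\chi_j=W^{-1/2}+e^{-c(j-x\vee y)/W}$$
with $c$ small. Note that $\sum_j\chi_j=o(W^2)$.

**Lemma 4.** Let $\mathsf c$ be a bounded deterministic diagonal matrix and $\mathbf 1$ the all-ones vector. On $\{j<\tau\}$, in every $L^p$:

1. $G'_{xy}$ and $G''_{xy}$ are $O(\chi_j)$;
2. $(G\Gamma\mathsf cG)_{xy}=O(\chi_j)$;
3. $(G\Gamma\mathsf c\mathbf 1)_x$ and $(\mathbf 1^T\mathsf c\Gamma G)_y$ are $O(1)$.

*Proof.* Each quantity is $O(1)$ when it is created, by (3.2) and (3.3). We apply (3.5) in each case.

(1) By (3.3),
$$\mathbb E_jG_{j+1}(w)=G(w)+\frac{g_0(w)-w}\kappa G'(w)+O(\mathcal Y\kappa^{-3/2}).$$
This holds together with two derivatives at $m$, and the fluctuations are $O_*(\mathcal Y/\kappa)$. Up to $O(\kappa^{-1/2})$, we have $g_0(m)=m$ and $g_0'(m)=1-q$. So $G'$ contracts by the factor $1-q/\kappa$, with $A_j\lesssim W^{-1/2}$. Then $G''$ contracts by $1-2q/\kappa$, with an extra source $O(|G'|/\kappa)$, so $A_j\lesssim\chi_j$.

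(2) The next value is
$$(1-\kappa^{-1})\big((G+\Delta G)\Gamma\mathsf c(G+\Delta G)\big)_{xy}+\gamma\mathsf c_{j+1}g^2Q_{xy}.$$
Apply (3.8) and (3.10) with a column of $\Gamma\mathsf cG$, or a row of $G\Gamma\mathsf c$, as test vector. Since $\|R\|\lesssim1$, the terms linear in $\Delta G$ are $O_*(\mathcal Y/\kappa)$ and have mean $O(\alpha\mathcal Y/\kappa^2)$.

Up to $O_*(\mathcal Y\kappa^{-2})$, the remaining new terms equal
$$g^2\big(h^*\tilde G\Gamma\mathsf c\tilde Gh+\gamma\mathsf c_{j+1}\big)Q_{xy}.$$
The prefactor of $Q_{xy}$ is a bounded $H_j$-measurable number plus $O_*(\kappa^{-1/2})$. So the mean is $O(|G'_{xy}|/\kappa+\mathcal Y\kappa^{-3/2})$. By (1), $A_j\lesssim\chi_j$.

(3) The next value of the first quantity is
$$(1-\kappa^{-1})((G+\Delta G)\Gamma\mathsf c\mathbf 1)_x-\gamma\mathsf c_{j+1}g(\tilde Gh)_x.$$
The vector $v'=\Gamma\mathsf c\mathbf 1$ has $v'^*Yv'\lesssim W$. Thus both new terms have size $O(\kappa^{-1/2})$ and conditional mean $O(\kappa^{-1})$ in $L^p$. So $A_j\lesssim1$. The second quantity is treated in the same way. ∎

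**Proposition 5.** Let $x_a$ be as in Theorem 1. Let $j\le N_0$ with $j/((4-E^2)W^2)\to s$. For any $K\in[0,W^\varepsilon]$,
$$\big((G_j)_{x_ax_b}-\delta_{ab}\operatorname{Re}m\big)/\operatorname{Im}m\Longrightarrow Z(s).$$

*Proof.* First take $K=W^\varepsilon$, so that $\mathbb P(\tau\le N)\to0$. Give each step the duration $1/((4-E^2)W^2)$. By (3.13) the processes are tight, with continuous limits. The jumps at creation tend to zero.

*Drift.* We claim that $\mathbb E_j\Delta G_{xy}=O(\chi_j/W^2)$ in $L^1$. Consider (3.9). By Lemma 4(1), the terms
$$\tilde GD\tilde GD\tilde G,\qquad \mathbb E_j\delta\;\mathbb E_jQ,\qquad \mathbb E_j[\delta^2]\;\mathbb E_jQ$$
obey this bound. So does $\mathbb E_j\delta\,\operatorname{Cov}_j(\delta,Q)$. By (3.4),
$$\operatorname{Cov}_j(\delta,Q_{xy})=(1+\theta)(\tilde GD\tilde GD\tilde G)_{xy}+\kappa^{-2}\sum_zk_z\Gamma_{zz}^2\tilde G_{xz}\tilde G_{zz}\tilde G_{zy}.$$
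In the sum, replace $\tilde G$ by $G$ and $G_{zz}$ by $m$. By (3.12) and the decay of $\Gamma$, the sum changes by $O(W^{-1/2})$. Lemma 4(2) bounds what remains.

It remains to bound the third cumulant of $(\delta,\delta,Q_{xy})$. This is the joint cumulant of three quadratic forms with matrices $A,A,A'$, where
$$A=D^{1/2}\tilde GD^{1/2},\qquad \|A\|\lesssim\kappa^{-1},\qquad \|A\|_{HS}\lesssim\kappa^{-1/2},$$
and $A'$ has rank one and norm $\lesssim\mathcal Y/\kappa$. It is a sum over connected graphs with three edges labelled $A,A,A'$ and all degrees at least two. Each vertex carries a summation index and a bounded cumulant.

The graphs are: three loops, a double edge with a loop, a triple edge, a triangle, and two loops joined by an edge. Cauchy–Schwarz bounds each by
$$C\|A\|\|A\|_{HS}\|A'\|\lesssim\mathcal Y\kappa^{-5/2},$$
except for two $A$-loops joined by $A'$. That term is a product of two sums of the form
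$$\kappa^{-3/2}\sum_zk'_z\Gamma_{zz}^{3/2}\tilde G_{zz}\tilde G_{xz}.$$
Each is $O(\kappa^{-3/2})$, by (3.12) and Lemma 4(3). This proves the claim, so the total drift tends to zero.

*Covariance.* Use (3.8) and (3.4). By (3.12), the fourth-cumulant terms sum to $o(1)$. The other terms of $\mathbb E_j[\Delta G_{xy}\Delta G_{x'y'}]$ are $\kappa^{-2}$ times products of entries of $G'$, up to negligible errors. They sum to $o(1)$ by Lemma 4(1). Finally, (3.1) and $|m|=1$ give
$$\mathbb E_j\big[\Delta G_{xy}\overline{\Delta G_{x'y'}}\big]=\kappa^{-2}(Y_{xx'}Y_{y'y}+\theta Y_{xy'}Y_{x'y}),$$
up to errors whose sum is $o(1)$. Since $4(\operatorname{Im}m)^2=4-E^2$, every limit is a conformal martingale with bracket (2.1). So it is $Z$.

For any other $K$, the matrix $\Gamma_j$ is multiplied by a scalar $1+o(1)$. By (3.2) the limit is unchanged. ∎

**Proof of Theorem 3.** Let $\mathcal G$ be the $n\times n$ corner of $G_L$ with $K=0$. The resolvent identity gives
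$$r_W=(1-\bar m\mathcal G)(1-m\mathcal G)^{-1}=\bar m^2(\mathcal G-m)(\mathcal G-\bar m)^{-1}.$$
Apply Proposition 5 with all $s_a=0$, and then Lemma 1. ∎

## 5. Removing the lead

The next proposition is a matrix analogue, for ensembles with a Gaussian component, of the scalar Cauchy law of Aizenman and Warzel [AW].

**Proposition 6.** Consider a sequence of self-adjoint matrices $\mathsf H=A+V$ over $\mathbb F$. Here $V$ is independent of $A$, with density proportional to $e^{-\beta\operatorname{tr}V^2/4\sigma^2}$, and $\sigma\to\infty$. For deterministic vectors $v_1,v_2,\dots$ over $\mathbb F$ put
$$\varphi(z)=\operatorname{tr}(\mathsf H-z)^{-1},\qquad \mathcal G_{ab}(z)=v_a^*(\mathsf H-z)^{-1}v_b.$$
Assume that $(\varphi,\mathcal G)\Rightarrow(\varphi_\infty,\mathcal G_\infty)$, entrywise and locally uniformly in $\operatorname{Im}z>0$. Assume also that, in probability as $K\to\infty$,
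$$\varphi_\infty(Km)\to m,\qquad \mathcal G_\infty(Km)\to Z_*,$$
where each corner $Z_*^{(n)}$ lies in $\mathfrak S_n$.

Then almost surely $\varphi_\infty$ and $\mathcal G_\infty$ are analytic at $0$. Given $Z_*$, the $n\times n$ corner of $\mathcal G_\infty(0)$ has law $\mathcal P_{Z_*^{(n)}}$.

*Proof.* Write $\mathsf H=O\Lambda O^*$, with eigenvalues $\lambda_i$ and eigenvectors $o_i$ having uniformly random phases. Given $A$, the pair $(\lambda,O)$ has density proportional to
$$\prod_{i<l}|\lambda_i-\lambda_l|^\beta\;e^{-\beta\sum\lambda_i^2/4\sigma^2}\;e^{\beta\operatorname{tr}(\Lambda O^*AO)/2\sigma^2}.$$
Let $I(\lambda)$ be the Haar integral of the last factor, and put
$$d_i=\partial_i\log I=\tfrac\beta{2\sigma^2}\,\mathbb E[o_i^*Ao_i\mid A,\lambda].$$
The function $\log I$ is convex and symmetric. Hence $d_i\le d_l$ whenever $\lambda_i<\lambda_l$.

Let $f\in C_c^\infty$ with $|f'|\le1/2$, and let $f[x,y]$ be its divided difference. Let $\Phi$ move each $\lambda_i$ to $\lambda_i+f(\lambda_i)$. By convexity, $\Phi$ multiplies the eigenvalue density, Jacobian included, by at least $e^{J(f)}$, where
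$$\begin{aligned}J(f)={}&\sum_id_if(\lambda_i)+\frac\beta2\sum_{i,l}\big(f[\lambda_i,\lambda_l]-f[\lambda_i,\lambda_l]^2\big)\\&-C\sum_{\lambda_i\in\operatorname{supp}f}\Big(1+\frac{\lambda_i^2+f(\lambda_i)^2}{\sigma^2}\Big).\end{aligned}$$
Thus, for every event $\Omega$ on which $J(f)\ge u$,
$$\mathbb P(\Omega)\le e^{-u}\,\mathbb P(\Phi\Omega). \tag{5.1}$$

*Step 1: for each $R$, $\max_{|\lambda_i|\le R}|d_i-\beta\operatorname{Re}m|\to0$ in probability.*

By Vitali's theorem we can let $K\to\infty$ so slowly that $K=o(\sigma^2)$ and $\varphi(Kz)\to m$ locally uniformly, in probability. The function $\varphi(Kz)$ is the Stieltjes transform of $\mu_K=K^{-1}\sum\delta_{\lambda_i/K}$. So $\mu_K\to\rho\,dx$ vaguely.

Take a smooth $f_0\ge0$ supported in $(1,2)$, with integral one. Then
$$\iint f_0[x,y]\,d\mu_K\,d\mu_K\to-2\rho\operatorname{Re}m. \tag{5.2}$$
To see this, take a smooth cutoff $\chi$ equal to one on $[-3,3]$. The Stieltjes transforms of $(1-\chi)\mu_K$ form a normal family across $(-3,3)$. So they converge uniformly on $[1,2]$ to
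$$\operatorname{Re}m-\rho\,\mathrm{p.v.}\!\int\frac{\chi(y)\,dy}{y-x}.$$
The principal-value term cancels the contribution of $\chi\mu_K\otimes\chi\mu_K$, which gives (5.2). The integral of $f_0[x,y]^2$ also has a finite limit.

Suppose that $d_i\ge\beta\operatorname{Re}m+\epsilon$ for some $|\lambda_i|\le R$. By monotonicity the same holds for all $\lambda_i\ge K$. For $f=aKf_0(\cdot/K)$ we get
$$K^{-2}J(f)\ge a\rho\epsilon-Ca^2-o_{\mathbb P}(1).$$
Take $a$ small. By (5.1), the event has probability $o(1)$. The lower bound on $d_i$ follows in the same way from $f=-aKf_0(-\cdot/K)$.

*Step 2: there is no pole at zero.*

Take $f_1$ equal to one on $[-1,1]$, supported in $[-4,4]$, with $|f_1'|\le1/2$. For $|x|\le4$,
$$\sum_{|\lambda_l|>5}(\lambda_l-x)^{-1}=O(|\varphi(i)|).$$
By Step 1 and the tightness of $\varphi(i)$, for large $L$ the following holds with probability close to one. The interval $[-4,4]$ contains at most $L$ eigenvalues, and $J(af_1)\ge-L$ for all $a\in[0,1]$.

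Intersect this event with the event that some $|\lambda_i|<\epsilon$. Its image under $\Phi$ has an eigenvalue within $\epsilon$ of $a$, and at most $L$ eigenvalues in $[-4,4]$. Averaging (5.1) over $a$ bounds the probability of the intersection by $2\epsilon Le^L$. So the limit has a spectral gap around zero.

*Step 3: the overlaps are Gaussian.*

Label the eigenvalues by increasing modulus. Let $U$ be a fixed orthogonal or unitary matrix acting on the first $k$ labels. By phase symmetry, $\mathbb E[O^*AO\mid A,\lambda]$ is diagonal. So, given $(A,\lambda)$, the relative entropy between the laws of $O$ and $OU^*$ is
$$\sum_{i\le k}(\Lambda-U\Lambda U^*)_{ii}\,(d_i-\beta\operatorname{Re}m). \tag{5.3}$$
The limiting spectrum is infinite, since $\varphi_\infty(Km)\to m\notin\mathbb R$. Hence each $\lambda_i$ is tight, and (5.3) tends to zero by Step 1. By Pinsker's inequality, so does the total variation distance.

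Fix $n$ and work with $n\times n$ corners. The vectors $w_i=(v_a^*o_i)_{a\le n}$ are tight, because $\operatorname{Im}\mathcal G(i)$ is. Pass to a joint limit. Rotating $k$ eigenvectors changes $\mathcal G(Km)$ by $O(\sum_{i\le k}|w_i|^2/K)$, so it does not change $Z_*$. Thus, given $(\lambda,Z_*)$, the sequence $(w_i)$ is invariant in law under all finite rotations.

By the Freedman–Dawid theorem [Da], such a sequence is conditionally i.i.d. centred Gaussian, with a random covariance $\Sigma$. Since $\mathcal G_\infty(Km)$ converges, $\mathcal G_\infty$ has no term linear in $z$. Therefore
$$\operatorname{Im}\mathcal G_\infty(Km)=\sum_iw_iw_i^*\operatorname{Im}\frac1{\lambda_i-Km}.$$
The weights are $O(1/K)$ and their sum tends to $\operatorname{Im}m$. The law of large numbers gives $\Sigma=\operatorname{Im}Z_*/\operatorname{Im}m$. Moreover
$$\mathcal G_\infty(0)=Z_*+\lim_{K\to\infty}\sum_iw_iw_i^*\Big(\frac1{\lambda_i}-\frac1{\lambda_i-Km}\Big).$$
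Write $Z_*^{(n)}=X+LL^*$ with $L$ the lower triangular Cholesky factor. Put
$$C_n=L^{-1}(\mathcal G_\infty(0)-X)(L^*)^{-1},\qquad U_n=(C_n-i)(C_n+i)^{-1}.$$
We have shown that, given $Z_*$, the law of $U_n$ is invariant under conjugation by $O(n)$ if $\beta=1$, and by $U(n)$ if $\beta=2$.

*Step 4: more symmetries.*

Let $\mathcal K$ be the group of Möbius automorphisms of $\mathfrak S_n$ that fix $Z_*^{(n)}$. It acts transitively on the compactified space of self-adjoint matrices, by $U\mapsto kUk'$, with $k'=k^T$ if $\beta=1$. Step 3 gives invariance under the subgroup fixing the boundary point $\infty$, which is $U=I$.

Now add $\sum_{a,b\le n}\Theta_{ab}v_av_b^*$ to $A$, with $\Theta$ self-adjoint over $\mathbb F$ and invertible. This replaces $\mathcal G$ by $(\mathcal G^{-1}+\Theta)^{-1}$, and likewise for larger corners with $\Theta\oplus0$. It changes $\varphi(z)$ by $O(n/\operatorname{Im}z)$. So the hypotheses still hold, and the new $Z_*$ generates the same $\sigma$-field.

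Apply Steps 1–3 to the new matrix. They show that the conditional law of $U_n$ is also invariant under the subgroup of $\mathcal K$ fixing $-\Theta^{-1}$. Take a countable dense set of $\Theta$. The closed invariance group then contains every conjugate of the first subgroup.

These conjugates generate a normal subgroup, which contains all maps $U\mapsto kUk'$ with $k,k'\in SU(n)$, again with $k'=k^T$ if $\beta=1$. Such maps act transitively on each level set of the determinant. So, given $Z_*$ and $\det U_n$, the matrix $U_n$ is COE or CUE conditioned on its determinant.

*Step 5: the determinant is uniform.*

We use a factorization in the spirit of [BHNY]. The matrix $C_{n-1}$ is a corner of $C_n$. With $u=(U_n)_{nn}$, Cramer's rule gives
$$\det U_{n-1}=-\frac{1-\bar u}{1-u}\det U_n.$$
For COE or CUE with $n\ge2$, the entry $u$ is independent of the determinant, as one sees by multiplying the first row and column by a phase. By Step 4, the same independence holds here given $Z_*$, and $u$ has its COE or CUE law.

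That law is rotation invariant, with $\mathbb E|u|^2\asymp1/n$ and $\mathbb E|u|^4\lesssim n^{-2}$. So for each integer $k\ne0$,
$$\big|\mathbb E[(\det U_{n-1})^k\mid Z_*]\big|=\big|1-k^2\mathbb E|u|^2+O_k(n^{-3/2})\big|\;\big|\mathbb E[(\det U_n)^k\mid Z_*]\big|.$$
The product of the prefactors over $n$ is zero. Hence all nonconstant Fourier coefficients of $\det U_n$ vanish. ∎

### Proof of Theorem 1

Let $D=D_N=\operatorname{diag}(S_{xN})$, so that $\operatorname{tr}D=1$. Put
$$\mathsf H=D^{-1/2}(H-E)D^{-1/2},$$
and let $v_a$ be column $x_a$ of $D^{-1/2}$. Extend the list of sites $x_a$ by the smallest unused ones. Then $\mathcal G_{ab}(z)=(H-E-zD)^{-1}_{x_ax_b}$. In particular, on $\{\tau>N\}$,
$$\mathcal G_{ab}(Km)=(G_N)_{x_ax_b},\qquad \varphi(Km)-m=e_N.$$

Use Lemmas 2 and 3 with $K$ large and fixed. Herglotz functions bounded at one point form a normal family, so $(\varphi,\mathcal G)$ is tight. Take a subsequential limit jointly with the entries of $G_{N_0}$, which depend on $K$ only by $o(1)$. By (b), (3.11) and Proposition 5, the limit satisfies the hypotheses of Proposition 6, with
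$$Z_*=\operatorname{Re}m+(\operatorname{Im}m)Z(t).$$

It remains to supply the Gaussian component. For $|z|\le K$, the spectral theorem for $\mathsf H$ gives
$$\big|\big((H-E-zD)^{-1}-G_N\big)_{xy}\big|\lesssim\Big(1+\frac K{\operatorname{dist}(z,\operatorname{spec}\mathsf H)}\Big)\sqrt{Y_{xx}Y_{yy}}. \tag{5.4}$$
Take $K=W^\varepsilon$ and fix $z$ with $\operatorname{Im}z>0$. By Lemmas 2 and 3, all entries of $(H-E-zD)^{-1}$ are $O(W^{2\varepsilon})$ with probability $1-O(W^{-100})$.

Put $\sigma^2=W^{1/10}$ and
$$\epsilon_{xy}=(1+\theta\delta_{xy})\,\sigma^2D_{xx}D_{yy}/S_{xy}\lesssim\sigma^2/W.$$
Following Lindeberg, replace the $\xi_{xy}$ one at a time by $\sqrt{1-\epsilon_{xy}}\,\xi_{xy}+\sqrt{\epsilon_{xy}}\,\xi'_{xy}$, with $\xi'_{xy}$ independent standard Gaussians. Every intermediate matrix satisfies our assumptions. The final $\mathsf H$ has the form $A+V$. Each replacement preserves the first two moments and changes each higher moment by $O(\epsilon_{xy})$.

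Let $F$ be a smooth compactly supported function of finitely many values of $\varphi$ and $\mathcal G$. Expand it to order $20$ in the entry being replaced, around zero. With probability $1-O(W^{-100})$ that entry is at most $W^{\varepsilon-1/2}$. So the resolvent bound persists when the entry is set to zero, and along the whole expansion. The $k$th derivatives of $F$ are then $O(W^{4k\varepsilon})$.

There are $O(W^4)$ entries, so the remainders and exceptional events contribute $o(1)$ in total. The other terms contribute at most
$$C\sum_{x,y}\epsilon_{xy}S_{xy}\,W^{-1/2+12\varepsilon}\lesssim\sigma^2W^{-1/2+12\varepsilon}\to0.$$
So both ensembles have the same limit $(\varphi_\infty,\mathcal G_\infty)$, and Proposition 6 applies to it.

As this limit has no pole at zero, $1/\operatorname{dist}(0,\operatorname{spec}\mathsf H)$ is tight. The convergence of $\mathcal G$ extends across the spectral gap, so $\mathcal G(0)\Rightarrow\mathcal G_\infty(0)$. Lemma 1 identifies its law. ∎

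## 6. Proof of Theorem 2

### Convergence

We sample the kernel, as in [KG]. Put $\mathcal Z=((H-E)^{-1}-\operatorname{Re}m)/\operatorname{Im}m$. Apply (5.4) at $z=0$ with $K$ large and fixed. With (3.11), it shows that
$$M_p=N^{-2}\sum_{x,y}|\mathcal Z_{xy}|^{2p}+N^{-1}\sum_x|\mathcal Z_{xx}|^{2p}$$
is tight for every $p$.

Let $\mathcal Z_n=(\mathcal Z_{x_ax_b})_{a,b\le n}$, where the $x_a$ are independent uniform sites. For $p\ge2$,
$$\mathbb E\Big[\big|\operatorname{tr}(\mathcal Z_n/n)^p-\operatorname{tr}(\mathcal Z/N)^p\big|^2\,\Big|\,H\Big]\le C_pM_p/n. \tag{6.1}$$
Indeed, expand the square. Terms with distinct sample indices have exactly the required means. The others form a fraction $O(1/n)$ of all terms, and Hölder's inequality bounds each by $M_p$.

For fixed $n$, Theorem 1 gives $\mathcal Z_n\Rightarrow Z(\infty)$, with uniform $s_a$. By (6.1), the laws of $(\operatorname{tr}(Z(\infty)/n)^p)_{p\ge2}$ form a Cauchy sequence in $n$, and $(\operatorname{tr}(\mathcal Z/N)^p)_{p\ge2}$ converges to their limit.

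Point measures on $\mathbb R\setminus\{0\}$ whose sum of squares is at most $M$ form a vaguely compact set. On this set the power sums of orders $p\ge3$ are continuous and separate points. So the spectra of $\mathcal Z/N$ and of $Z(\infty)/n$ have a common limit, and their largest moduli are tight. The eigenvalues of $\mathcal Z/N$ are
$$\frac1{\pi N\rho(\lambda_k-E)}+O(1/N).$$
Inverting them proves the convergence.

Since convergence holds along every admissible sequence $(N,W)$, a diagonal argument gives continuity in $t$. At $t=0$, the matrix $Z(\infty)$ is the Cayley transform of COE or CUE. The limit is then $\mathrm{Sine}_\beta$.

### A variance bound

Let $R=(nZ^{-1}-z)^{-1}$ with $\operatorname{Im}z>0$. This is a bounded holomorphic function of $Z$, hence a conformal martingale. So $\mathbb E\operatorname{tr}R(\infty)=-n/(z+in)$. Therefore the spectrum of $nZ(\infty)^{-1}$ has intensity $n^2/(\pi(n^2+x^2))$.

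We have $dR=P\,dB\,P'$ for matrices $P,P'$, with $P'=P^T$ if $\beta=1$. The bracket of $\operatorname{tr}R$ is at most the sum of the brackets of all entries of $R$. For $\beta=2$ and $\beta=1$ respectively, this is the inequality
$$\|P'P\|_{HS}^2\le\|P\|_{HS}^2\|P'\|_{HS}^2,\qquad 2\|P^TP\|_{HS}^2\le\|P\|_{HS}^4+\operatorname{tr}(PP^*)^2.$$
At $z=i$ we obtain
$$\operatorname{Var}\operatorname{tr}R(\infty)\le\mathbb E\|R(\infty)\|_{HS}^2=\mathbb E\operatorname{Im}\operatorname{tr}R(\infty)\le1.$$
By conformality, the imaginary part carries half of this variance.

Let $\Pi$ be a limit point as $t\to\infty$ of $\Xi_{\beta,t}$ dilated by $\pi$. Put $f(x)=(1+x^2)^{-1}$. Uniform integrability shows that $\Pi$ has intensity $1/\pi$. Fatou's lemma then gives
$$\operatorname{Var}\Pi(f)\le\tfrac12=\mathbb E\,\Pi(f^2). \tag{6.2}$$

We show below that $\Pi$ is infinitely divisible. It is then a Poisson superposition of clusters $\nu$, with some intensity $\Lambda$ [Ka]. In these terms (6.2) reads
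$$\int\nu(f)^2\,d\Lambda\le\int\nu(f^2)\,d\Lambda.$$
Since $f>0$, every cluster is a single point. So $\Pi$ is Poisson.

### Infinite divisibility

Let the $s_a$ now form a Poisson process of intensity $n/t$ on $[0,t]$. This does not change the $n\to\infty$ limit. For an interval $J$, let $Y_J$ be the block of $Y$ indexed by $s_a\in J$. Put
$$y_J=\operatorname{tr}Y_J/n,\qquad z_J=y_J^2-\operatorname{tr}Y_J^2/n^2\in[0,y_J^2].$$
Condition on the $s_a$, and let $s\ge\sup J$. By (2.1), every principal $2\times2$ minor of $Y_J$ has drift $-2$ times itself. Also $d\langle y_J\rangle\ge2(y_J^2-z_J)\,ds$. Hence
$$\mathbb Ez_J(s)\le y_J(0)^2e^{-2(s-\sup J)},\qquad \frac d{ds}\mathbb Ey_J^{1/2}\le-\tfrac14\mathbb Ey_J^{1/2}+\tfrac14(\mathbb Ez_J)^{1/4}.$$
It follows that $\mathbb Ey_J^{1/2}(s)\lesssim y_J(0)^{1/2}e^{-(s-\sup J)/4}$.

Fix $k$ and split $[0,t]$ into $k$ equal intervals $I$. Cut each $I$ into intervals of length about one, sum the last bound over them, and average over the $s_a$. This gives
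$$\mathbb E\int_{\sup I}^\infty y_I^{1/2}\,ds\lesssim t^{-1/2}.$$
The process $y=y_{[0,t]}$ is a nonnegative local martingale with $\mathbb Ey(0)=1$. So $\sup y$ is tight. After time $\sup I$, the rows of $Z/n$ belonging to $I$ have total bracket at most $8\int y_I\,y\,ds$. This tends to zero in probability, and the same holds for columns. Therefore
$$\frac1n\Big\|Z(\infty)-\bigoplus_I\operatorname{Re}Z_I(\sup I)\Big\|_{HS}\to0$$
in probability as $t\to\infty$, uniformly in $n$.

Each block $Z_I$ is an autonomous diffusion that equals $iI$ until the left endpoint of its interval. So the $k$ summands are independent and identically distributed. By Weyl's inequality, and after passing to subsequences, $\Pi$ is a superposition of $k$ i.i.d. point processes. Since $k$ is arbitrary, $\Pi$ is infinitely divisible. ∎

## 7. Proof of Theorem 4

We use the moment equations of Mello and Stone [MS]. For $p_k=\operatorname{tr}T^k$, (1.2) gives, in the time variable $v$,
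$$\begin{aligned}dp_1&=-(p_1^2+\theta p_2)\,dv+dM_1,\\ dp_2&=(2p_1^2-4p_1p_2+O(p_1))\,dv+dM_2,\\ dp_3&=(6p_1p_2-6p_1p_3-3p_2^2+O(p_1))\,dv+dM_3.\end{aligned}$$
Here $d\langle M_1\rangle=\frac4\beta(p_2-p_3)\,dv$ and $d\langle M_k\rangle=O(p_1)\,dv$.

Put $R=1/p_1$, $x=p_2/p_1$, $y=p_3/p_1$ and $\varrho_v=v+1/n$. Then
$$R_v=\varrho_v+\int_0^v\big(\theta xR+O(R^2)\big)\,dv'+M_v,\qquad d\langle M\rangle=\tfrac4\beta(x-y)R^3\,dv. \tag{7.1}$$
Stop when $|R_v-\varrho_v|=\varrho_v/2$. Until then the integral is $O(\varrho_v^2)$ and $\langle M\rangle_v=O(\varrho_v^4)$. Apply the exponential martingale inequality on dyadic ranges of $\varrho_v$. It shows that stopping occurs before time $s$ with probability $O(e^{-c/s^2})$.

Before stopping,
$$dx=p_1(2-3x)\,dv+d\mathcal E_1,\qquad dy=p_1(6x-3x^2-5y)\,dv+d\mathcal E_2.$$
The $\mathcal E_i$ have bounded drift and bounded bracket density. So $\sup_{v\le s}|\mathcal E_i|\to0$ in probability. For fixed $a\in(0,1]$ we have $\int_0^{as}p_1\,dv\gtrsim\log(1+ans)\to\infty$. Hence $x(as)\to2/3$ and $y(as)\to8/15$ in probability.

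At time $s$, the integral in (7.1) is therefore $(\theta/3+o_{\mathbb P}(1))\varrho_s^2$, and
$$\langle M\rangle_s=\Big(\frac2{15\beta}+o_{\mathbb P}(1)\Big)\varrho_s^4.$$
The martingale central limit theorem gives
$$p_1-\frac1{\varrho_s}=-\frac{R_s-\varrho_s}{R_s\varrho_s}\Longrightarrow\mathcal N\Big(-\frac\theta3,\ \frac2{15\beta}\Big).$$

On the unstopped event the left side is bounded in every $L^p$, by (7.1). For the stopped event, use
$$\frac d{dv}\mathbb Ep_1^k\le-k\,\mathbb Ep_1^{k+1}+C_k\,\mathbb Ep_1^{k-1}.$$
With Jensen's inequality this gives $\mathbb Ep_1(s)^k\lesssim s^{-k}$. So the stopped event contributes $o(1)$ to every moment. ∎
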